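\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dm}{\dd\mathsf m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\tf}{t_{\rm fin}}
\newcommand{\jam}{\mathsf j}

\title[Boltzmann--Grad limit on almost logarithmic times]
{A Periodic Boltzmann--Grad Limit on Almost Logarithmic Times\\ in Every Fixed Dimension $d\ge3$}
\author{Claude}
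\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the Boltzmann equation from hard spheres of diameter $\eps$ on $\T^d$, $d\ge3$, up to times of order $|\log\eps|/\log|\log\eps|$, as long as the Boltzmann solution keeps a Gaussian bound. Earlier derivations far from equilibrium reach times of order $\log|\log\eps|$. The rescaled $s$-particle correlations converge in $L^1$ at rate $\eps^{1/(2d)}$, uniformly for $s$ up to a negative power of $\eps$. The activity and the size of the solution may grow on the same scale as the time.

The proof does not expand in collision histories. It is a stability estimate for the BBGKY hierarchy in a mixed norm. Some particles are pinned and are measured in the supremum norm. The others are centred at the Boltzmann solution and are averaged over diverging beams. Recollisions among pinned particles cost nothing, and a beam rarely meets a given Lipschitz curve. A weak damping of the Liouville density prevents pinned particles from staying close together, and a cluster cut closes the hierarchy on each time layer.
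\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Problem and context}

In the scaling of Grad \cite{Grad}, a gas of about $\eps^{1-d}$ hard spheres of diameter $\eps$ should be described by the Boltzmann equation. Lanford \cite{Lanford} proved this for a fraction of the mean free time; see \cite{GST} for a complete treatment. Deng, Hani and Ma extended the derivation to the lifespan of a regular solution, on $\R^d$ in \cite{DHMlong} and on $\T^2$ and $\T^3$ in \cite{DHMtorus}; see also the exposition \cite{Bourbaki}. Hua \cite{Hua} treated $\T^d$ for $d\ge4$. Long-time results for short-range potentials are due to OpenAI \cite{OpenAI} and to Deng, Jiang and Wu \cite{DJW}.

In these works the final time is fixed or grows at most like $\log|\log\eps|$. The remark after Theorem~1 of \cite{DHMlong} asks whether this can be improved, for instance to $|\log\eps|$. We reach that scale on the torus, up to a factor $\log|\log\eps|$.

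\subsection{Main theorem}

A \emph{configuration} $Z$ is a finite family of particles $z_i=(x_i,v_i)\in\T^d\times\R^d$. Distances between positions are taken on $\T^d=\R^d/\mathbb Z^d$. Put $\mu=\alpha\eps^{1-d}$ and
\[
 \dm(Y)=\sum_{p\ge0}\frac{\mu^p}{p!}\dd y_1\cdots\dd y_p .
\]
The grand-canonical ensemble with profile $n_0$ has the following probability density with respect to $\mathsf m$:
\[
 \rho^0(Z)=\mathcal Z^{-1}\prod_i n_0(z_i)\prod_{i<j}\1_{\{|x_i-x_j|>\eps\}}.
\]
If $\rho(t)$ is its transport by the hard-sphere flow, the rescaled correlations are
\[
 f_s(t,z_1,\dots,z_s)=\int\rho\bigl(t,\{z_1,\dots,z_s\}\cup Y\bigr)\dm(Y).
\]
These are the objects of \cite{DHMtorus,Hua}. The limiting equation is
\begin{equation}\label{eq:B}
 (\partial_t+v\cdot\nabla_x)n=\alpha Q(n,n),\qquad
 Q(n,n)=\iint B\,\bigl(n(v')n(v_*')-n(v)n(v_*)\bigr)\dd\omega\dd v_*,
\end{equation}
where $B=((v-v_*)\cdot\omega)_+$, $v'=v-B\omega$ and $v_*'=v_*+B\omega$.

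\begin{theorem}[Periodic limit on almost logarithmic times]\label{thm:main}
For every $d\ge3$ and $\beta>0$ there exist $c_0,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Suppose that $\alpha,A,\tf>0$ satisfy
\begin{equation}\label{eq:range}
 \max(1,\alpha)\max(1,A)\max(1,\tf)\le c_0\,\frac{|\log\eps|}{\log|\log\eps|}.
\end{equation}
Let $n\ge0$ be a mild solution of \eqref{eq:B} on $[0,\tf]$ with initial value $n_0$, with mass one, and with
\begin{equation}\label{eq:hyp}
 \sup_{0\le t\le\tf}\|e^{2\beta|v|^2}n(t)\|_\infty\le A,\qquad
 \|e^{2\beta|v|^2}\nabla_xn_0\|_\infty\le A .
\end{equation}
Then, for all $0\le t\le\tf$ and $1\le s\le\eps^{-c_0}$,
\begin{equation}\label{eq:main}
 \|f_s(t)-n(t)^{\otimes s}\|_{L^1((\T^d\times\R^d)^s)}\le\eps^{1/(2d)} .
\end{equation}
\end{theorem}

Since $f_s$ vanishes on overlapping configurations, \eqref{eq:main} remains true when $n(t)^{\otimes s}$ is multiplied by the hard-core indicator. The hypotheses on $n$ are those of the two earlier periodic theorems, which compare with ours as follows. Here $L=|\log\eps|$, the parameters $\alpha,A,\tf$ are at least one, and small constants are omitted.
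\begin{center}\small
\begin{tabular}{@{}llllll@{}}
\toprule
 & dimension & $\alpha A\tf$ & $\alpha A$ & $s$ & rate\\
\midrule
\cite{DHMtorus} & $2,3$ & $\sqrt{\log L}$ & $\sqrt{\log L}$ & $L$ & $\eps^{\theta(d)}$\\
\cite{Hua} & $\ge4$ & $\log L$ & $\sqrt{\log L}$ & $L$ & $\eps^{1/(400d)}$\\
Theorem~\ref{thm:main} & $\ge3$ & $L/\log L$ & $L/\log L$ & $\eps^{-c_0}$ & $\eps^{1/(2d)}$\\
\bottomrule
\end{tabular}
\end{center}
The main gain is the range of $\alpha A\tf$. For fixed $\tf$, the remark in \cite{DHMlong} already indicates that the method of that paper would allow $s\le\eps^{-\kappa}$ with $\kappa$ depending on $\tf$, and a rate close to $\eps$ when $s=1$.

\subsection{Scope of the main result}

No estimate from the long-time papers above is used. We import two classical facts about hard spheres, stated in Section~\ref{sec:flow}.

Several ideas have earlier sources. Centred correlation errors are due to Pulvirenti and Simonella \cite{PS}. Denlinger \cite{Denlinger} propagated, for short times, a partial factorization in which some particles stay correlated. Time layers with rapidly varying particle cutoffs come from \cite{BGS,DHMlong}, and the truncation of large clusters from \cite{DHMlong}. The integration over cluster translations follows \cite{BGSS}. Control of a supremum norm by hyperplane integrals goes back to Carleman \cite{Carleman}; see also \cite{GPV}. Closest to our beams are the exposure estimates of \cite{OpenAI}, which keep a scattering parameter hidden until a contact occurs. Mixed norms and smoothing by collisions also appear in the short-time theory of Qi \cite{Qi}. What we add is a norm in which the hierarchy satisfies a closed stability estimate, together with the damping and the weights that this estimate needs.

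\subsection{Organization}

Section~\ref{sec:overview} states the technical theorem and explains the strategy. Section~\ref{sec:kinetic} concerns the Boltzmann equation alone. Section~\ref{sec:flow} derives the hierarchy and the initial estimate. Sections~\ref{sec:clusters} and~\ref{sec:beams} contain the cluster estimates and the one-layer estimate. The layers are joined in Section~\ref{sec:global}. Section~\ref{sec:scope} records the limits of the method, and Appendix~\ref{app:parameters} fixes the constants.

\section{Main Technical Theorem and Proof Strategy}\label{sec:overview}

\subsection{The long-time obstruction}

Write $\pi$ for a symbol whose products have the correlation functions as averages, and put $g=\pi-n$. Formally,
\begin{equation}\label{eq:formal}
 Q(\pi,\pi)-Q(n,n)=Q(\pi,g)+Q(g,n).
\end{equation}
A Gronwall estimate for $g$ therefore needs a supremum bound on $\pi$, and smallness of $g$ only after an integration in velocity. Smallness cannot hold pointwise, because particles that have collided are correlated. But these correlations lie on thin sets. A particle created in \eqref{eq:formal} has at least two free velocity components when $d\ge3$, and its backward ray misses any prescribed Lipschitz curve with high probability.

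We accordingly take a supremum over the $\pi$-variables and an average over the $g$-variables. Collisions among the former preserve their weight, so they never have to be enumerated. Two difficulties remain. A new ray is not generic when a third particle is near its starting point, and the number of particles must stay below a small power of $\eps^{-1}$. We deal with both by removing a small amount of mass from the ensemble.

\subsection{Parameters and the damped ensemble}

Replace $A$ by $\max(1,A)$, and put $\bar\alpha=\max(1,\alpha)$, $T=\max(1,\tf)$ and $L=|\log\eps|$. With constants $C_1,C_2,c_1,\sigma$ fixed in Appendix~\ref{app:parameters}, set
\begin{gather*}
 b=\min(1,\beta/16),\qquad k=2d^2,\qquad \Theta=C_1A,\qquad \tau=c_1/(\bar\alpha\Theta),\\
 P=\eps^{-\sigma^2},\qquad W=\eps^{-\sigma},\qquad \zeta=\eps^{3/(5d)},\qquad \eta=\eps^{11/(20d)},\\
 \delta=\eps/\zeta,\qquad \kappa=W\delta/\zeta,\qquad t_*=\delta/(8\sqrt P).
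\end{gather*}
For $1\le\ell\le\mathfrak L=\lceil\tf/\tau\rceil$, the $\ell$th layer is $I_\ell=[t_{\ell-1},t_\ell]$, where $t_\ell=\min(\ell\tau,\tf)$. Its cutoffs are
\[
 J_\ell=\lceil\sqrt P\rceil\lceil L\rceil^{3(\mathfrak L-\ell)},\qquad K_\ell=\lceil L\rceil^2J_\ell .
\]
Constants $C$ depend on $d$ and $\beta$. The exponents in $P^C$ and $W^C$ depend only on $d$, and in particular not on $\sigma$. Appendix~\ref{app:parameters} verifies that
\begin{equation}\label{eq:arith}
 \begin{gathered}
 \bar\alpha,\ \Theta,\ T,\ 2J_0,\ 8^{\mathfrak L}\le P,\qquad \bar\alpha\Theta T=o(\log P),\\
 t_*\le\delta\le\zeta,\qquad P^C/W=o(1),\qquad P^CW^C\zeta/\eta=o(1).
 \end{gathered}
\end{equation}

Write $|Z|$ for the number of particles in $Z$, $E(Z)=\sum|v_i|^2$ for its energy, and $\|Z\|=|Z|+E(Z)$ for its \emph{size}. A trajectory is \emph{regular} on a compact time interval if it has no overlap and finitely many contacts, all of them non-grazing and occurring one at a time. At a contact we identify the outgoing state with the incoming one, and we use the incoming representative. The \emph{clusters} on the interval are the connected components of the collision graph. A union of clusters moves as if it were alone.

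\begin{definition}[Jams and cuts]\label{def:jam}
A configuration $S$ with $E(S)\le P$ is a \emph{jam}, written $\jam(S)=1$, in either of two cases:
\begin{enumerate}[label=(J\arabic*)]
\item $|S|=2$, $|x_1-x_2|\le\delta$ and $|v_1-v_2|\le\kappa$;
\item $k\le|S|\le2k$, and the backward flow of $S$ alone is regular, with a single cluster, on some interval $[-u,0]$ with $u\le\zeta$.
\end{enumerate}
Otherwise $\jam(S)=0$. Put $V(Z)=W\sum_{S\subset Z}\jam(S)$.

A configuration $S$ is an \emph{$\ell$-witness} if $|S|\le2K_\ell$, $\|S\|>K_\ell$, and the forward flow of $S$ alone is regular, with at most $2J_\ell$ clusters, on some interval $[0,u]$ with $u\le\tau$. Let $\mathcal C_\ell$ be the set of configurations that contain an $\ell$-witness.
\end{definition}

For $t\in I_\ell$, let $Z(\cdot)$ be the backward trajectory with $Z(t)=Z$, and put
\begin{equation}\label{eq:rho}
 \rho^\ell(t,Z)=\rho^0(Z(0))\exp\Bigl(-\int_0^tV(Z(u))\dd u\Bigr)\prod_{j=1}^\ell\1_{\{Z(t_{j-1})\notin\mathcal C_j\}} .
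\end{equation}
Set $\rho^\ell(t,Z)=0$ if this trajectory is not regular on $[0,t]$. The dynamics is unchanged, and $0\le\rho^\ell\le\rho$. Define
\[
 F^\ell(t,z)=\int\rho^\ell(t,z\cup Y)\dm(Y),
\]
and let $F^0(0,z)$ be the same integral of $\rho^0$. These functions are defined at \emph{every} configuration $z$, including the empty one.

\subsection{Main technical theorem}

Let $R$ and $H$ be disjoint finite label sets, whose particles are called \emph{pinned} and \emph{centred}. With the version of $n$ given by Lemma~\ref{lem:version}, put
\[
 G^\ell_{R,H}(t,z)=\sum_{H'\subset H}(-1)^{|H\setminus H'|}F^\ell(t,z_{R\cup H'})\prod_{i\in H\setminus H'}n(t,z_i).
\]
For $i\in H$ we have, at every point, the \emph{splitting identity}
\begin{equation}\label{eq:split}
 G_{R,H}=G_{R\cup\{i\},H\setminus\{i\}}-n(z_i)\,G_{R,H\setminus\{i\}} .
\end{equation}

Let $\Lambda=C_2\bar\alpha\Theta$ and $\theta(t)=P^{-1}e^{\Lambda t}$. By \eqref{eq:arith}, $\theta\le P^{-1/2}$ on $[0,T]$. With $\hat t=(t-t_{\ell-1})/\tau$, the one-particle weights are
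\[
 \phi=\Theta e^{t/T-b(2-t/T)|v|^2},\qquad
 \psi=\frac{\theta e^{|v|}}{1+\theta e^{|v|}}\,\phi,\qquad
 q_\ell=e^5\Theta\, e^{\hat t-\frac b8(2-\hat t)|v|^2}.
\]
The weight of a configuration is
\begin{equation}\label{eq:Psi}
 \Psi^\ell_{R,H}(t,z)=\eta^{\1_{\{H\ne\varnothing\}}}\prod_{i\in R}\phi(t,v_i)\prod_{i\in H}\psi(t,v_i)
 +e^{-bJ_\ell/8}\prod_{i\in R\cup H}q_\ell(t,v_i).
\end{equation}
It depends on the pinned particles only through their number and total energy. The first term carries the convergence. The second is exponentially small for small configurations and dominates for large ones.

\begin{definition}[Beams and tests]\label{def:beam}
A \emph{shell} is a set $\{jP^{-4}\le|v|^2<(j+1)P^{-4}\}$, $j=0,1,\dots$. A \emph{beam at time $t$} is a Borel measure $\gamma$ on $\T^d\times\R^d$ of mass at most one, carried by one shell, such that
\begin{equation}\label{eq:beam}
 \gamma\{(x,v):|x-(t-u)v-a|\le r\}\le\frac{Wr^2}{(t-u+t_*)^2}
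 \qquad(a\in\T^d,\ r>0,\ -1\le u\le t).
\end{equation}
A \emph{test at time $t\in I_\ell$} consists of sets $R,H$ with $|R|+|H|\le2J_\ell$, a configuration $z_R$, and a product $\bg=\bigotimes_{i\in H}\gamma_i$ of beams at time $t$.
\end{definition}

Backward free transport maps a beam at time $t$ to a beam at each earlier time.

\begin{theorem}[Mixed-norm stability]\label{thm:tech}
Under the hypotheses of Theorem~\ref{thm:main}, every test at a time $t\in I_\ell$ satisfies
\begin{equation}\label{eq:tech}
 \int\frac{|G^\ell_{R,H}(t,z_R,z_H)|}{\Psi^\ell_{R,H}(t,z_R,z_H)}\dd\bg(z_H)\le8^\ell .
\end{equation}
Moreover $F^\ell(t,z)\le8^\ell(e^3\Theta)^{|z|}e^{-bE(z)/2}$ whenever $|z|\le2J_\ell$.
\end{theorem}

\subsection{Proof architecture}

The weights are supersolutions of the one-particle inequalities suggested by \eqref{eq:formal} (Lemma~\ref{lem:weights}). On each layer, the cut $\mathcal C_\ell$ gives a pointwise bound that settles all configurations of size at least $J_\ell/2$ (Lemma~\ref{lem:apriori}). For the others we integrate the hierarchy once along the backward flow. A centred particle created away from all other particles forms a new beam (Lemma~\ref{lem:fresh}), and the damping makes the remaining creations rare (Lemma~\ref{lem:crowd}). The result is an inequality for the norm in \eqref{eq:tech} with coefficient $\frac12+o(1)$ on its right side (Proposition~\ref{prop:layer}).

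\section{Kinetic Estimates and Weights}\label{sec:kinetic}

Define the shifted operators
\begin{align*}
 Q^+_\eps(f,h)(x,v)&=\iint B\,f(x,v')\,h(x-\eps\omega,v_*')\dd\omega\dd v_*,\\
 Q^-_\eps(f,h)(x,v)&=f(x,v)\iint B\,h(x+\eps\omega,v_*)\dd\omega\dd v_*,
\end{align*}
and $Q_\eps=Q^+_\eps-Q^-_\eps$. Let $\nu_\eps$ be the last integral with $h=n$. We omit the subscript when $\eps=0$; thus $\nu$ is a constant multiple of $\int|v-v_*|n(v_*)\dd v_*$. In Carleman's variables,
\begin{equation}\label{eq:carleman}
 v'=v-\lambda\omega,\quad v_*'=v+w,\quad v_*=v-\lambda\omega+w,\qquad
 B\dd\omega\dd v_*=\lambda\dd\lambda\dd\omega\dd w,
\end{equation}
where $\lambda>0$ and $w\in\omega^\perp$. We use the identities
\[
 \lambda\dd\lambda\dd\omega=|v'-v|^{2-d}\dd v',\qquad
 \int_{\Sph^{d-1}}\int_{\omega^\perp}h(w)\dd w\dd\omega=|\Sph^{d-2}|\int_{\R^d}\frac{h(w)}{|w|}\dd w .
\]
They show that, at every $v$, the collision integrals ignore null sets of velocities. Put $\langle v\rangle=1+|v|$.

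\begin{lemma}[Exponential moment]\label{lem:exp}
For $a>0$,
\[
 \iint B\,e^{-a|v_*|^2}\bigl(e^{|v'|}+e^{|v_*'|}+e^{|v_*|}\bigr)\dd\omega\dd v_*\le C(a,d)\,e^{|v|}.
\]
\end{lemma}

\begin{proof}
Put $r=|v-v_*|$ and $B=rc$ with $0\le c\le1$. Then $|v'|\le|v_*|+r(1-c^2/2)$ and $|v_*'|\le|v_*|+rc$. Since $d\ge3$, the variable $c$ has a bounded density on the sphere. The integrals over $[0,1]$ of $rce^{-rc^2/2}$, $rce^{-r(1-c)}$ and $rce^{-r}$ are at most one. The angular integral is therefore at most $Ce^{-a|v_*|^2}e^{|v_*|+r}\le Ce^{|v|}e^{-a|v_*|^2+2|v_*|}$.
\end{proof}

\begin{lemma}[Gain is dominated by loss]\label{lem:gain}
If $0\le n\le Ae^{-2\beta|v|^2}$ almost everywhere in $v$, then $Q^+(n,n)(v)\le CAe^{-\beta|v|^2/4}\nu(v)$ for every $v$.
\end{lemma}

\begin{proof}
We split the domain in \eqref{eq:carleman} into four parts.

If $|w|\le\min(\lambda,1)$, then $n(v_*')\le CAe^{-\beta|v|^2}$, and the $w$-integral gives $C\lambda^{d-1}$. What remains is $\int|v'-v|n(v')\dd v'\le C\nu$.

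If $\lambda\le\min(|w|,1)$, then $n(v')\le CAe^{-\beta|v|^2}$, and the $\lambda$-integral gives $|w|^2/2$. What remains is $C\int|w|n(v+w)\dd w\le C\nu$.

Otherwise $\lambda,|w|\ge1$. By energy conservation, one of $v',v_*'$, say $\xi$, has $|\xi|^2\ge|v|^2/2$, so that $n(\xi)\le Ae^{-\beta|v|^2/2}e^{-\beta|\xi|^2}$. If $\xi=v_*'$, the $w$-integral of $e^{-\beta|\xi|^2}$ is bounded, and $\int_{\lambda\ge1}\lambda^{2-d}n(v')\dd v'\le C\nu$. If $\xi=v'$, then $\int\lambda e^{-\beta|\xi|^2}\dd\lambda\le C\langle v\rangle$, and $\int_{|w|\ge1}|w|^{-1}n(v+w)\dd w\le C\nu$.
\end{proof}

\begin{lemma}[A pointwise version]\label{lem:version}
After a modification on null sets, $n$ solves \eqref{eq:B} along every free trajectory, and at every $(t,x,v)$
\begin{gather}
 0\le n\le CAe^{-\beta|v|^2/4},\qquad Q^+(n,n)\le CAe^{-\beta|v|^2/4}\nu,\label{eq:nbound}\\
 |Q^+_\eps(n,n)-Q^+(n,n)|+e^{-\beta|v|^2/4}|\nu_\eps-\nu|\le\eps P\langle v\rangle e^{-\beta|v|^2/4}.\label{eq:defect}
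\end{gather}
\end{lemma}

\begin{proof}
Let $n^a=n(t,x+a,v)$, with collision frequency $\nu^a$, and put $h=n^a-n$. Then
\[
 (\partial_t+v\cdot\nabla_x+\alpha\nu^a)h=\alpha\bigl(Q^+(h,n^a)+Q^+(n,h)-Q^-(n,h)\bigr).
\]
The quantity $N(t)=\|e^{2\beta|v|^2-|v|}h(t)\|_\infty$ is finite. Since $\nu^a\ge0$, energy conservation and Lemma~\ref{lem:exp} give $N(t)\le A|a|+C\alpha A\int_0^tN$. Hence $N(t)\le A|a|e^{C\alpha At}$.

For each $t$, choose the representative that is Lipschitz in $x$ for almost every $v$, and let $n_0$ satisfy its Gaussian bound everywhere. Then $\nu$ and $Q^+(n,n)$ are defined everywhere and are continuous in $x$. Lemma~\ref{lem:exp} and \eqref{eq:arith} give \eqref{eq:defect}, and Lemma~\ref{lem:gain} gives the second bound in \eqref{eq:nbound}.

Now redefine $n$ by solving $(\partial_t+v\cdot\nabla_x+\alpha\nu)n=\alpha Q^+$ along every free trajectory, with these coefficients. For each $t$, the new function equals the old one for almost every $v$ and, by continuity, for all $x$. So $\nu$, $Q^+$ and their shifted versions are unchanged. The first bound in \eqref{eq:nbound} follows from the second by comparison for this linear equation.
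\end{proof}

For functions of $v$ alone, put $\cQ(f,h)=Q^+(f,h)+Q^+(h,f)+Q^-(f,h)$.

\begin{lemma}[Supersolution weights]\label{lem:weights}
On $I_\ell$, with $q=q_\ell$,
\begin{equation}\label{eq:moderate}
 n\le\Theta e^{-2b|v|^2}\le\min(\phi,q),\qquad \phi\le2P\psi,\qquad
 |Q_\eps(n,n)-Q(n,n)|\le\eps P^C\min(\phi,q),
\end{equation}
and
\begin{align}
 \alpha Q^+_\eps(n,n)+\alpha\cQ(\phi,\psi)&\le\tfrac12(\partial_t+\alpha\nu_\eps)\phi,\label{eq:W1}\\
 \alpha\cQ(\phi,\psi)&\le\tfrac12\partial_t\psi,\label{eq:W2}\\
 \alpha Q^+_\eps(n,n)+\alpha\cQ(q,q)&\le\tfrac12\partial_tq.\label{eq:W3}
\end{align}
The functions $\phi,\psi,q$ and their time derivatives are positive, and each varies by a factor $1+O(P^{-2})$ on a shell.
\end{lemma}

\begin{proof}
For large $C_1$, \eqref{eq:moderate} follows from Lemma~\ref{lem:version}. Put $\chi=\psi/\phi$. Then
\[
 \partial_t\log\phi=\frac{1+b|v|^2}T,\qquad
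 \partial_t\log\psi=\frac{1+b|v|^2}T+\Lambda(1-\chi),\qquad
 \partial_t\log q=\frac{1+b|v|^2/8}\tau .
\]
The last assertion follows, because $|v|$ varies by at most $P^{-2}$ on a shell.

We have $\phi(v')\phi(v_*')=\phi(v)\phi(v_*)$ and $\chi\le\min(1,\theta e^{|v|})\le2\chi$. Lemma~\ref{lem:exp} therefore gives
\[
 \alpha\cQ(\phi,\psi)\le C\alpha\Theta\,\phi\,\min(\langle v\rangle,\theta e^{|v|}).
\]
If $\theta e^{|v|}\ge P^{-1/4}$, then $|v|\ge\frac14\log P$, and the right side is at most $b|v|^2\phi/(4T)$ by \eqref{eq:arith}. If $\theta e^{|v|}\le P^{-1/4}$, it is at most $\phi/(4T)$. Thus $\alpha\cQ(\phi,\psi)\le\frac14\partial_t\phi$. By \eqref{eq:nbound} and \eqref{eq:defect}, we also have $\alpha Q^+_\eps(n,n)\le\frac12\alpha\nu_\eps\phi+\phi/(4T)$ for large $C_1$. This proves \eqref{eq:W1}.

If $\chi\ge\frac12$, then $\frac14\partial_t\phi\le\frac12\partial_t\psi$. If $\chi\le\frac12$, then $\alpha\cQ(\phi,\psi)\le C\alpha\Theta\psi\le\frac14\Lambda\psi$ for large $C_2$. This proves \eqref{eq:W2}. Finally, the left side of \eqref{eq:W3} is at most $C\alpha\Theta\langle v\rangle q$, which suffices when $c_1$ is small.
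\end{proof}

\section{Microscopic Flow and Initial Correlations}\label{sec:flow}

We use two known results.
\begin{enumerate}[label=(F\arabic*)]
\item Almost every non-overlapping configuration has a trajectory that is regular on all compact intervals, and the flow preserves Lebesgue measure. See \cite{Alexander}, \cite[Chapter~4]{GST} and, for the torus, \cite[Section~4]{Hua}.
\item A system of $m$ identical hard spheres in $\R^d$ has at most $(32m^{3/2})^{m^2}$ collisions \cite{BFK}.
\end{enumerate}

\subsection{The hierarchy along a prescribed trajectory}

Beams are singular measures, so we need the hierarchy along every regular trajectory and not merely almost every one; compare \cite{Simonella}. Fix $\ell$ and $t$. Write $\langle\prod_{i\in I}\pi(z_i)\rangle=F^\ell(t,z_I)$, and extend the bracket linearly, treating values of $n$ as scalars. With $g=\pi-n$,
\[
 G_{R,H}=\Bigl\langle\prod_{i\in R}\pi(z_i)\prod_{i\in H}g(z_i)\Bigr\rangle .
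\]

\begin{lemma}[Pointwise hierarchy]\label{lem:BBGKY}
Let $z(\cdot)$ be a regular trajectory on a subinterval of $I_\ell$. Then $F^\ell(u,z(u))$ is absolutely continuous in $u$, with derivative
\[
 \alpha\sum_i\Bigl\langle Q_\eps(\pi,\pi)(z_i)\prod_{j\ne i}\pi(z_j)\Bigr\rangle
 -W\sum_{S\subset z}\int\jam(S\cup y)F^\ell(u,z\cup y)\dm(y).
\]
If the backward trajectory ceases to be regular at a time $u_0\ge t_{\ell-1}$, then $F^\ell(u,z(u))\to0$ as $u\downarrow u_0$.
\end{lemma}

\begin{proof}
Let $\Phi_u$ be the flow of the unspecified particles alone. By (F1),
\[
 F^\ell(u,z(u))=\int\rho^\ell(u,z(u)\cup\Phi_uY)\dm(Y).
\]
The map $(u,\omega)\mapsto x_i(u)+\eps\omega-uv_*$ has Jacobian $\eps^{d-1}|(v_i-v_*)\cdot\omega|$. By this and (F1), the contacts of $\Phi_uY$ with the prescribed particle $i$ occur with intensity
\[
 \alpha\,|(v_i-v_*)\cdot\omega|\dd u\dd\omega\dd v_*\dm(Y'),
\]
where $Y'$ consists of the other unspecified particles. For almost every $Y$, these contacts are finite in number and transversal, and they do not coincide in time with any other contact.

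Between contacts, the integrand either vanishes because of an overlap or decays at rate $V$, by \eqref{eq:rho}. When an overlap begins, it drops to zero from its value at the incoming configuration. When an overlap ends, it jumps from zero to its value at the outgoing configuration, which is its value at the reflected one. Integration of the jumps gives $Q^-_\eps$ and $Q^+_\eps$. Integration of $V\rho^\ell$ gives the last sum. All integrals converge absolutely, since for fixed $\eps$ the number of particles is bounded and $\rho^\ell\le C_\eps e^{-2\beta E}$.

For the last claim, the integrand at time $u$ vanishes unless $\Phi Y$ touches $z$ during $(u_0,u]$. Such $Y$ contribute $O_\eps(u-u_0)$.
\end{proof}

From now on, pinned particles move backward by their own hard-sphere flow and centred particles move freely. Suppose that on some time interval the centred particles stay at distance greater than $\eps$ from all other particles. Then each $z_{R\cup H'}(\cdot)$ is a hard-sphere trajectory there. We combine Lemma~\ref{lem:BBGKY} with \eqref{eq:B} and the identity
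\[
 Q_\eps(\pi,\pi)=Q^+_\eps(\pi,g)-Q^-_\eps(\pi,g)+Q^+_\eps(g,n)+Q^+_\eps(n,n)-\nu_\eps\pi .
\]
It follows that
\[
 \Bigl(\frac{\mathrm d}{\mathrm du}+V(z_R)+\alpha\sum_{i\in R\cup H}\nu_\eps(z_i)\Bigr)G_{R,H}
\]
is the sum of the following terms. In (a)--(c), the listed expression replaces the factor of the \emph{parent} $i$ in the bracket.
\begin{enumerate}[label=(\alph*)]
\item For $i\in R\cup H$, the \emph{fresh terms} $\alpha Q^+_\eps(\pi,g)$, $-\alpha Q^-_\eps(\pi,g)$ and $\alpha Q^+_\eps(g,n)$. Their new $g$-variable is the \emph{fresh particle}.
\item For $i\in R$, the term $\alpha Q^+_\eps(n,n)$.
\item For $i\in H$, the term $\alpha(Q_\eps(n,n)-Q(n,n))$.
\item For $S\subset R\cup H$, the \emph{jam terms} $-W\int\jam(z_S\cup y)\,G_{R\cup S\cup y,H\setminus S}\dm(y)$, without the part in which $S\subset R$ and $y=\varnothing$.
\end{enumerate}
Let $\Sigma$ be the sum of these terms, with absolute values taken under all integral signs. Then
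\begin{equation}\label{eq:duhamel}
 |G_{R,H}(t,z)|\le|G_{R,H}(u_0,z(u_0))|+\int_{u_0}^tD(u)\,\Sigma(u,z(u))\dd u,
\end{equation}
where
\[
 D(u)=\exp\Bigl(-\int_u^t\bigl(V(z_R)+\alpha\sum_{i\in R}\nu_\eps(z_i)\bigr)\Bigr)\le1 .
\]
If the pinned trajectory ceases to be regular before reaching $u_0$, the integral stops at that time and the first term is absent. This convention applies to all time integrals below.

\subsection{The initial estimate}

\begin{lemma}[Initial correlations]\label{lem:initial}
We have $F^0(0,z)\le\prod_in_0(z_i)$. If every centred particle is at distance greater than $2\eps$ from all other particles, then $|G^0_{R,H}(0,z)|\le\Psi^1_{R,H}(0,z)$.
\end{lemma}

\begin{proof}
The first bound follows by dropping exclusions. Let $O_i$ be the closed ball of radius $\eps$ about $x_i$. Then
\[
 G^0_{R,H}=\prod_{i\in H}n_0(z_i)\int\rho^0(z_R\cup Y)\prod_{i\in H}\bigl(\1_{\{Y\text{ misses }O_i\}}-1\bigr)\dm(Y).
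\]
The integrand vanishes unless $Y$ has a particle in each of the disjoint balls $O_i$. The first bound then gives $|G^0_{R,H}|\le(CA\mu\eps^d)^{|H|}\prod_{R\cup H}n_0(z_i)$. Since $CA\mu\eps^d=C\alpha A\eps\le\eta/(2P)$, the claim follows from \eqref{eq:moderate}.
\end{proof}

\section{Cluster Estimates and Damping}\label{sec:clusters}

\subsection{Mergers}

\begin{lemma}[Merger volume]\label{lem:merger}
Fix a configuration $z$, possibly empty, and the velocities of $p$ further particles $y$. Put $m=|z|+p$ and $E=E(z\cup y)$. For $0\le j\le p$, let $X_j(u)\subset\T^{dp}$ be the set of positions of $y$ for which the flow of $z\cup y$ is regular on some $[0,u']$, $u'\le u$, and has there at most $p-j$ clusters disjoint from $z$. Then
\begin{equation}\label{eq:merger}
 |X_j(u)|\le\frac{\bigl(C\eps^{d-1}u\,m(m+E)\bigr)^j}{j!},\qquad
 \frac{\mu^p}{p!}|X_j(\tau)|\le\mu^{p-j}(C\alpha\tau)^je^{2m+bE/8}.
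\end{equation}
The same holds for the backward flow.
\end{lemma}

\begin{proof}
Regard all of $z$ as one vertex $o$, and consider partitions of $\{o,1,\dots,p\}$. Call a block \emph{connected by time $u$} if its particles, moving alone, have a regular trajectory up to some time $u'\le u$ at which its collision graph is connected. Let $a_j(u)$ be the sum, over the partitions with $p+1-j$ blocks, of the measure of the positions for which all blocks are connected by time $u$. Then $a_0\le1$. Stopping the flow at its $j$th merger shows that $|X_j(u)|\le a_j(u)$.

Take positions counted in $a_{j+1}(u)$, and let $u'$ be the last time at which a block becomes connected. This block is the union of two smaller blocks, each already connected, which touch at time $u'$. One of them does not contain $o$. A translation of that one changes no connection time in the finer partition. The translations that produce a contact of particles $i,i'$ during $\mathrm du'$ have measure at most $C\eps^{d-1}|v_i-v_{i'}|\dd u'$. By energy conservation, the sum of $|v_i-v_{i'}|$ over all pairs is at most $m(m+E)$. Hence
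\[
 a_{j+1}(u)\le C\eps^{d-1}m(m+E)\int_0^ua_j(u')\dd u',
\]
which proves the first bound. For the second, use $m^j/p!\le m^j/j!\le e^m$ and $(m+E)^j/j!\le(8/b)^je^{b(m+E)/8}$.
\end{proof}

\subsection{Jams}

\begin{lemma}[Jams are rare]\label{lem:jam}
For every configuration $S$, including the empty one,
\[
 \int_{y\ne\varnothing}\jam(S\cup y)\dm(y)\le P^CW^C\zeta .
\]
\end{lemma}

\begin{proof}
All velocities lie in the ball of radius $\sqrt P$. In case (J1), the integral is at most
\[
 P^C\eps^{2-2d}\delta^d\kappa^d=P^CW^d\eps^2\zeta^{-3d}=P^CW^d\eps^{1/5}\le P^CW^d\zeta .
\]
In case (J2), apply the first bound in \eqref{eq:merger} with $u=\zeta$ and $p=|y|\le2k$. If $S\ne\varnothing$, take $j=p\ge1$, which gives $P^C\zeta^p$. If $S=\varnothing$, take $j=p-1\ge k-1$, which gives $P^C\eps^{1-d}\zeta^{k-1}\le P^C\zeta$.
\end{proof}

\begin{lemma}[Damped crowding time]\label{lem:crowd}
Let $t\in I_\ell$ and $\|z_R\|\le P$. Let $\mathcal T$ be the set of $u\in[t_{\ell-1},t]$ at which two particles of $z_R(u)$ are within distance $\delta$. Then $\int_{\mathcal T}D(u)\dd u\le P^C/W$.
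\end{lemma}

\begin{proof}
Since $\int DV\dd u\le1$, the times at which $V\ge W$ contribute at most $1/W$. Let $U$ be the set of the remaining times, at which $z_R(u)$ contains no jam. It suffices to bound $|\mathcal T\cap U|$.

Let $u\in U$. On $[u-\zeta,u]$, every cluster has fewer than $k$ particles. Indeed, the first cluster to reach $k$ particles in backward time has at most $2k$ particles and would be a jam of type (J2). All speeds are at most $\sqrt P$, so each cluster stays in a ball of radius $o(1)$ and lifts to $\R^d$. By (F2), each particle has at most $C$ collisions in this window.

The relative motion of any pair in the window thus consists of at most $C$ segments of length $o(1)$. A segment with speed greater than $\kappa$ spends time at most $2\delta/\kappa$ within distance $\delta$. A segment with smaller speed does not meet $\mathcal T\cap U$ through this pair, by (J1). So the window contains at most $CP^2\delta/\kappa$ of $\mathcal T\cap U$.

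Divide the layer into at most $2/\zeta$ intervals of length $\zeta$. In each one, choose $u\in U$ arbitrarily close to the supremum of $U$ there. We obtain $|\mathcal T\cap U|\le CP^2\delta/(\kappa\zeta)=CP^2/W$.
\end{proof}

\subsection{The layer cut}

\begin{lemma}[Pointwise bound and cost of the cut]\label{lem:apriori}
Suppose that, at time $t_{\ell-1}$,
\begin{align}
 F^{\ell-1}(z)&\le2M(e\Theta)^{|z|}e^{-bE(z)}&&\text{if }\|z\|\le K_\ell,\label{eq:H1}\\
 F^{\ell-1}(z)&\le M(e^3\Theta)^{|z|}e^{-bE(z)/2}&&\text{if }|z|\le2J_{\ell-1}.\label{eq:H2}
\end{align}
Then
\begin{align}
 F^\ell(t,z)&\le4M(e^3\Theta)^{|z|}e^{-bE(z)/2}&&\text{if }t\in I_\ell,\ |z|\le2J_\ell,\label{eq:C1}\\
 0\le F^{\ell-1}(t_{\ell-1},z)-F^\ell(t_{\ell-1},z)&\le Me^{-J_\ell}&&\text{if }|z|\le J_\ell.\label{eq:C2}
\end{align}
\end{lemma}

\begin{proof}
Write $J=J_\ell$ and $K=K_\ell$. We first claim that if $\rho^\ell(t,Z)\ne0$, then any union of at most $2J$ clusters of $Z(\cdot)$ on $[t_{\ell-1},t]$ has size at most $K$. The number of particles in the $2J$ most populous clusters on $[t_{\ell-1},u]$ starts below $K$ and at most doubles at each collision. If it ever exceeded $K$, these clusters would form a witness at the first such time. So the union has at most $K$ particles. If its size exceeded $K$, it would itself be a witness. This proves the claim.

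In the integral defining $F^\ell(t,z)$, let $y\subset Y$ consist of the particles in the clusters that meet $z$. The configurations $z\cup y$ and $Y\setminus y$ move independently on $[t_{\ell-1},t]$. Drop $V$ and the cut, and integrate $Y\setminus y$ using (F1). This leaves $F^{\ell-1}(t_{\ell-1},\cdot)$, evaluated at the backward image of $z\cup y$, whose size is at most $K$. By \eqref{eq:H1} and Lemma~\ref{lem:merger} with $j=p=|y|$,
\[
 F^\ell(t,z)\le2M(e^3\Theta)^{|z|}e^{-7bE(z)/8}\sum_{p\ge0}(C\alpha\Theta\tau)^p .
\]
This proves \eqref{eq:C1} for small $c_1$.

The difference in \eqref{eq:C2} is at most
\[
 \sum_{S_0\subset z}\int\1_{\{S_0\cup y\text{ is an $\ell$-witness}\}}F^{\ell-1}(t_{\ell-1},z\cup y)\dm(y).
\]
Here $|z\cup y|\le J+2K\le2J_{\ell-1}$, so \eqref{eq:H2} applies. Insert $1\le e^{b(\|S_0\cup y\|-K)/8}$, and apply Lemma~\ref{lem:merger} to $S_0\cup y$ with $j=(p-2J)_+$. A factor $e^{-bE(y)/4}$ remains for the velocity integration. For small $c_1$ we obtain
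\[
 Me^{-bK/8}\,2^J\eps^{-2dJ}\sum_{p\ge0}(C\Theta)^{J+p}(C\alpha\tau)^{(p-2J)_+}
 \le Me^{-bK/8}\eps^{-3dJ}.
\]
Since $K\ge L^2J$, this is at most $Me^{-J}$.
\end{proof}

\section{Beam Geometry and the One-Layer Estimate}\label{sec:beams}

Fix a layer, write $J=J_\ell$, and omit the superscript $\ell$. A test is \emph{small} if all configurations allowed by its shells have size at most $J$. All speeds in a small test are at most $\sqrt P$. If a test is not small, all these configurations have size at least $J/2$.

\begin{proposition}[One-layer stability]\label{prop:layer}
Assume \eqref{eq:C1}. Assume also that every small test at time $t_{\ell-1}$ satisfies
\begin{equation}\label{eq:bottom}
 \int\1_{\rm sep}\frac{|G_{R,H}(t_{\ell-1})|}{\Psi_{R,H}(t_{\ell-1})}\dd\bg\le2M,
\end{equation}
where $\1_{\rm sep}$ requires each centred particle to be at distance greater than $2\eps$ from all other particles. Then $\int|G_{R,H}|/\Psi_{R,H}\dd\bg\le8M$ for every test at every time in $I_\ell$.
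\end{proposition}

Let $\cN$ be the larger of $4M$ and the supremum of these integrals. By \eqref{eq:C1} and \eqref{eq:moderate}, for $|z|\le2J$,
\begin{equation}\label{eq:large}
 |G_{R,H}|\le4M(e^4\Theta)^{|z|}e^{-bE(z)/2}\le4Me^{-b\|z\|/4}\prod_iq_\ell(v_i)
 \le4Me^{bJ/8-b\|z\|/4}\,\Psi_{R,H}.
\end{equation}
Thus $\cN$ is finite, and $|G_{R,H}|\le4M\Psi_{R,H}$ pointwise when $\|z\|\ge J/2$.

A test has at most $P$ particles. By Lemma~\ref{lem:weights}, $\Psi$ and $\partial_t\Psi$ vary by a factor $1+o(1)$ over its shells. We may therefore evaluate them at any one reference point. In particular, every test satisfies
\begin{equation}\label{eq:norm}
 \int|G_{R,H}|\dd\bg\le(1+o(1))\,\cN\,\Psi_{R,H}.
\end{equation}

\subsection{Beams avoid curves}

\begin{lemma}[Avoidance]\label{lem:avoid}
Let $\gamma$ be a beam at time $t$ with speeds at most $\sqrt P$, and put $x(u)=x-(t-u)v$. Let $a(\cdot)$ be a $\sqrt P$-Lipschitz curve in $\T^d$, defined on a subinterval of $[-1,t]$. Then
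\[
 \gamma\{\exists u:|x(u)-a(u)|\le2\eps\}\le P^CW\zeta,\qquad
 \int\gamma\{|x(u)-a(u)|\le\delta\}\dd u\le2\sqrt W\delta .
\]
\end{lemma}

\begin{proof}
Take a time grid of mesh $\eps$ starting at the upper end of the interval. On the first event, the distance is at most $4\sqrt P\eps$ at some grid time. By \eqref{eq:beam}, its measure is at most $\sum_{j\ge0}16WP\eps^2(j\eps+t_*)^{-2}\le CWP\eps/t_*$. Now use $\eps/t_*=8\sqrt P\zeta$. The second quantity is at most $\int_0^\infty\min(1,W\delta^2/r^2)\dd r$.
\end{proof}

Only the speed of the curve matters. It may be a pinned trajectory with any number of collisions. By Fubini's theorem, it may also be the free trajectory of another centred particle.

\subsection{Crude bounds}

To \emph{freeze} a centred particle is to fix its state instead of integrating it. A frozen particle need not come from a beam.

\begin{lemma}[Cost of freezing]\label{lem:crude}
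Consider a small test, and write $\Psi=\Psi_{R,H}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $z_S\cup y$ is a jam and the particles of $S\cap H$ are frozen, then
\[
 \int|G_{R\cup S\cup y,H\setminus S}|\dd\bg_{H\setminus S}\le P^C\cN\Psi/\eta .
\]
\item The $\bg$-integral of the fresh terms of a pinned parent is at most $P^C\cN\Psi$.
\item The $\bg$-integral of the terms \textup{(c)} is at most $\eps P^C\cN\Psi/\eta$.
\item If at most two centred particles are frozen, the integral of $|G_{R,H}|+\Sigma$ over the other beams is at most $P^CW\cN\Psi/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each term, freeze also the parent or the members of the jam, if they are centred. Apply \eqref{eq:split} to every frozen particle that is still centred, and to the fresh particle. This gives boundedly many functions $G_{R',H'}$, multiplied by values of $n$. Each has at most $J+2k\le2J$ particles. The particles of $H'$ still carry their original beams, and $z_{R'}$ does not depend on them. So \eqref{eq:norm} applies.

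It remains to compare weights. By \eqref{eq:moderate}, pinning a centred particle, or replacing it by a factor $n$, increases the weight by a factor at most $2P$. There is one further factor $\eta^{-1}$ if $H\ne\varnothing$ and $H'=\varnothing$. This does not occur in (ii), where $H'=H$. A new pinned particle costs $C\Theta$. Since $\phi$ and $q_\ell$ are Gaussians, energy conservation bounds each collision integral by $C\Theta\langle v_i\rangle\le P^C$ times the weight of the parent. There are at most $P^C$ parents and subsets $S$. The integrals over $y\ne\varnothing$ are bounded by Lemma~\ref{lem:jam}, and (iii) uses the last bound in \eqref{eq:moderate}. Finally, integrate the parent or the jam members against their beams, which have mass at most one.
\end{proof}

\subsection{A fresh particle forms a beam}

Fix a small test at time $t$, and transport it backward. Call $z_H$ \emph{clear} if every centred particle stays at distance greater than $2\eps$ from all other particles during $[t_{\ell-1},t]$, as long as the pinned trajectory is regular. A particle is \emph{isolated} at time $u$ if it is then at distance greater than $\delta$ from all others. Let $\cQ_i\Psi$ be obtained from \eqref{eq:Psi} by replacing the $i$th factor of the first product by $\cQ(\phi,\psi)(v_i)$, and that of the second by $\cQ(q_\ell,q_\ell)(v_i)$.

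\begin{lemma}[Fresh-particle estimate]\label{lem:fresh}
Let $u\in[t_{\ell-1}+t_*,t]$ be a time at which $z_R(u)$ has no contact. Let $i\in R\cup H$, and freeze $i$ if it is centred. Integrate the three fresh terms of $i$ in $\Sigma(u)$ over the other beams, on the set where $z_H$ is clear and $i$ is isolated at time $u$. The result is at most
\[
 (1+o(1))\,\cN\,\alpha\cQ_i\Psi(u)+P^C\bigl(W^{-1}+W\zeta/\eta\bigr)\cN\Psi(u).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the law of the fresh velocity.}
By \eqref{eq:carleman}, each fresh term is $\alpha$ times an outer integral of an inner integral over the velocity $\xi$ of the fresh particle:
\begin{center}\small
\begin{tabular}{@{}lllll@{}}
\toprule
term & outer measure & pinned parent & fresh position $x_*$ & inner measure\\
\midrule
$Q^+_\eps(\pi,g)$ & $\lambda\dd\lambda\dd\omega$ & $(x_i,v_i-\lambda\omega)$ & $x_i-\eps\omega$ & area on $v_i+\omega^\perp$\\
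$Q^-_\eps(\pi,g)$ & $\mathrm d\omega$ & $(x_i,v_i)$ & $x_i+\eps\omega$ & $((v_i-\xi)\cdot\omega)_+\dd\xi$\\
$Q^+_\eps(g,n)$ & none & removed & $x_i$ & $|\xi-v_i|^{2-d}h(\xi)\dd\xi$\\
\bottomrule
\end{tabular}
\end{center}
In the last row, $\xi=v_i-\lambda\omega$ and $h(\xi)=\int_{\omega^\perp}n(x_i-\eps\omega,v_i+w)\dd w$. In each row, once the outer variables are fixed, neither $x_*$ nor the new pinned configuration depends on $\xi$ or on the other beam variables.

Let $G'$ and $\Psi'$ be the function and the weight of the new configuration. Let $\vartheta$ be the inner measure multiplied by $\Psi'(u)/\Psi(u)$, with the other centred velocities at their reference values. By \eqref{eq:moderate}, the outer integrals of the total masses of the three measures $\vartheta$ sum to at most $\cQ_i\Psi/\Psi$. By energy conservation and $\psi\le\phi\le2P\psi$, the measure $\vartheta$ has density at most $P^C$ with respect to the inner measure in the first two rows, and with respect to $|\xi-v_i|^{2-d}\dd\xi$ in the third. Since $d-1\ge2$, in all three cases
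\begin{equation}\label{eq:frostman}
 \vartheta\{\xi:|\xi|\le\sqrt P,\ |\xi-\xi_0|\le r\}\le P^Cr^2\qquad(\xi_0\in\R^d,\ r>0).
\end{equation}

Fix the outer variables and a shell $\mathcal S$ for $\xi$. If the new configurations are not all of size at most $J$, then \eqref{eq:large} bounds the integral over this shell by $(1+o(1))\cN\Psi\vartheta(\mathcal S)$. Suppose from now on that they are. Then all speeds are at most $\sqrt P$. This case involves at most $P^5$ shells, and a set of outer variables of measure at most $P^C$.

\emph{Step 2: a short backward flight.}
During $[u-t_*,u]$, each particle moves by at most $\delta/8$. By isolation, the parent and the fresh particle meet no other particle, and the other particles keep their previous trajectories. In the first two rows, the parent and the fresh particle are in incoming contact at time $u$, so they separate in backward time. The other centred particles remain clear. Hence \eqref{eq:duhamel} applies to the new configuration:
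\begin{equation}\label{eq:short}
 |G'(u)|\le|G'(u-t_*)|+\int_{u-t_*}^u\Sigma'(u')\dd u' .
\end{equation}
We now drop the restriction to the clear and isolated set. With the fresh particle frozen, Lemma~\ref{lem:crude}(iv) bounds the contribution of the last integral by $t_*P^CW\cN\Psi\vartheta(\mathcal S)/\eta$.

\emph{Step 3: the new beam.}
At a time $u'\in[-1,u-t_*]$, the free position of the fresh particle is $x_*-(u-u')\xi$. Requiring it to lie in a ball of radius $r\le\sqrt d$ in $\T^d$ confines $\xi$ to at most $P^C$ balls of radius $r/(u-u')$. By \eqref{eq:frostman}, the image of
\[
 \frac{\vartheta|_{\mathcal S}}{\vartheta(\mathcal S)+P^C/W}\qquad\text{under}\qquad\xi\mapsto(x_*-t_*\xi,\xi)
\]
is therefore a beam at time $u-t_*$. Together with the transported old beams and the new pinned configuration, it forms a test. The weight $\Psi'$ increases with time and is unaffected by pinned collisions. So the first term in \eqref{eq:short} contributes at most
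\[
 (1+o(1))\,\cN\,\Psi\,\bigl(\vartheta(\mathcal S)+P^C/W\bigr).
\]
Sum over the shells, integrate the outer variables, and use $t_*\le\zeta$ and $\cQ_i\Psi\le P^C\Psi$.
\end{proof}

\subsection{Proof of the one-layer estimate}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
By \eqref{eq:large}, it suffices to consider a small test at a time $t\in I_\ell$. If $z_R$ is not regular at time $t$, then $G_{R,H}=0$. Otherwise let $\Psi(u)$ be the weight along the trajectory of a reference point. It is increasing, and its derivative is $\partial_t\Psi$, because pinned collisions conserve energy. Call a contribution \emph{negligible} if it is $o(1)\cN\Psi(t)$. We use \eqref{eq:arith} throughout.

\emph{Step 1: configurations that are not clear.}
This set is covered by at most $P^2$ events, each involving one or two centred particles. Each event has measure at most $P^CW\zeta$, by Lemma~\ref{lem:avoid}. Freeze the particles involved and apply Lemma~\ref{lem:crude}(iv). The contribution to $\int|G_{R,H}(t)|\dd\bg$ is at most $P^CW^2\zeta\cN\Psi/\eta$, which is negligible.

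On the clear set, apply \eqref{eq:duhamel} with $u_0=t_{\ell-1}$. By \eqref{eq:bottom}, the first term contributes at most $(2+o(1))M\Psi(t)$. It remains to integrate $D\Sigma$.

\emph{Step 2: early times and non-isolated centred particles.}
The times $u<t_{\ell-1}+t_*$ are negligible, by Lemma~\ref{lem:crude}(iv). So is the set of $(u,z_H)$ at which some centred particle is not isolated. Indeed, freeze the one or two centred particles involved, and combine Lemma~\ref{lem:crude}(iv) with the second bound of Lemma~\ref{lem:avoid}. We discard both sets.

\emph{Step 3: shifts and jams.}
The terms (c) are negligible by Lemma~\ref{lem:crude}(iii). The jam terms with $y\ne\varnothing$ are negligible by Lemmas~\ref{lem:jam} and~\ref{lem:crude}(i).

A jam term with $y=\varnothing$ has $S\cap H\ne\varnothing$. Type (J1) was discarded in Step~2. For type (J2), follow the backward flow of $z_S(u)$ alone, up to the first collision that involves a centred particle. Until then, the centred members move freely and $S\cap R$ follows its own flow. Thus, during $[u-\zeta,u]$, a centred ray touches either another centred ray or a trajectory determined by $z_{S\cap R}(u)$. By Lemma~\ref{lem:avoid}, this event has measure at most $P^CW\zeta$. Lemma~\ref{lem:crude}(i) shows that these terms are also negligible.

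\emph{Step 4: crowded pinned parents.}
If a pinned parent is not isolated, its neighbour is pinned, by Step~2. So $u$ lies in the set $\mathcal T$ of Lemma~\ref{lem:crowd}. By that lemma and Lemma~\ref{lem:crude}(ii), its fresh terms contribute at most $P^C\cN\Psi/W$. This is negligible; it matters here that no factor $\eta^{-1}$ appears.

\emph{Step 5: the main terms.}
What remains are the fresh terms of isolated parents and the terms (b). Apply Lemma~\ref{lem:fresh} to the former and \eqref{eq:norm} to the latter. The errors in Lemma~\ref{lem:fresh}, summed over at most $P$ parents, are negligible. Now apply \eqref{eq:W1} and \eqref{eq:W2} to the first product in \eqref{eq:Psi}, and \eqref{eq:W3} to the second. The main terms total at most
\[
 \Bigl(\frac12+o(1)\Bigr)\cN\int_{t_{\ell-1}}^tD(u)\Bigl(\partial_u+\alpha\sum_{i\in R}\nu_\eps(z_i(u))\Bigr)\Psi(u)\dd u
 \le\Bigl(\frac12+o(1)\Bigr)\cN\Psi(t),
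\]
because the integrand is at most $\frac{\mathrm d}{\mathrm du}(D\Psi)$.

All the errors are uniform in the test. For small $\eps$ we conclude that $\cN\le\max(4M,\,3M+\frac35\cN)$. Since $\cN$ is finite, $\cN\le8M$.
\end{proof}

\section{Layer restart and proof of the main theorem}\label{sec:global}

\subsection{Induction over layers}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Put $M=8^{\ell-1}$. If $\ell=1$, then \eqref{eq:H1} and \eqref{eq:H2} follow from Lemma~\ref{lem:initial}. If $\ell>1$, then \eqref{eq:H2} is part of the induction hypothesis. Moreover, at time $t_{\ell-1}$, the second term of $\Psi^{\ell-1}$ is at most
\begin{equation}\label{eq:tail}
 e^{-bJ_{\ell-1}/8}(e^6\Theta)^{|z|}.
\end{equation}
Since $J_{\ell-1}\ge LK_\ell$, this is at most $(e\Theta)^{|z|}e^{-bE(z)}$ when $\|z\|\le K_\ell$. The first term obeys the same bound. So \eqref{eq:tech} with $H=\varnothing$ gives \eqref{eq:H1}. Lemma~\ref{lem:apriori} now gives \eqref{eq:C1}, which is the second assertion of the theorem, and \eqref{eq:C2}.

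It remains to check \eqref{eq:bottom}. Let $\|z\|\le J_\ell$. At time $t_{\ell-1}$, the second term of $\Psi^\ell$ is at least $e^{-J_\ell}(e^5\Theta)^{|z|}$. By \eqref{eq:C2},
\[
 |G^\ell_{R,H}-G^{\ell-1}_{R,H}|\le(1+\Theta)^{|z|}Me^{-J_\ell}\le M\Psi^\ell_{R,H}.
\]
For $\ell=1$, Lemma~\ref{lem:initial} now gives \eqref{eq:bottom}. For $\ell>1$, the same lower bound and \eqref{eq:tail} show that $\Psi^{\ell-1}_{R,H}\le\Psi^\ell_{R,H}$ at this time, so \eqref{eq:bottom} follows from the induction hypothesis. Proposition~\ref{prop:layer} completes the induction.
\end{proof}

\subsection{Final aggregation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t\in I_\ell$ and $s\le\eps^{-c_0}\le P^{1/3}$. The definition of $G$ inverts to
\begin{equation}\label{eq:invert}
 F^\ell(t,z_1,\dots,z_s)=\sum_{H\subset\{1,\dots,s\}}G^\ell_{\varnothing,H}(t,z_H)\prod_{i\notin H}n(t,z_i).
\end{equation}

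The term $G^\ell_{\varnothing,\varnothing}=F^\ell(t,\varnothing)$ is the surviving mass. By \eqref{eq:C2}, each cut removes at most $Pe^{-\sqrt P}$. By Lemmas~\ref{lem:BBGKY} and~\ref{lem:jam} and the pointwise bound of Theorem~\ref{thm:tech}, the damping removes mass at a rate at most $P^CW^C\zeta$. Hence $0\le1-F^\ell(t,\varnothing)\le\eta$.

The product of Haar measure on $\T^d$ with any probability measure on a shell is a beam. Indeed, the left side of \eqref{eq:beam} is then at most $Cr^2$, and $C(T+2)^2\le W$. Summing \eqref{eq:norm} over products of shells gives, for $H\ne\varnothing$,
\[
 \|G^\ell_{\varnothing,H}(t)\|_{L^1}\le2\cdot8^\ell\int\Psi^\ell_{\varnothing,H}\dd v_H
 \le2P\bigl(\eta P^{-|H|/3}+e^{-b\sqrt P/8}P^{|H|}\bigr).
\]
Here we used $\int\psi\dd v\le C\Theta P^{-1/2}\le P^{-1/3}$ and $\int q_\ell\dd v\le P$. Since $n(t)$ has mass one, \eqref{eq:invert} yields
\[
 \|F^\ell(t)-n(t)^{\otimes s}\|_{L^1}
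 \le\eta+2P\bigl(\eta(1+P^{-1/3})^s+e^{-b\sqrt P/8}(1+P)^s\bigr)\le7P\eta .
\]

Finally we remove the damping and the cuts. We have $F^\ell(t)\le f_s(t)$ almost everywhere. The flow conserves the number of particles, so $\int f_s(t)=\int f_s(0)\le1$ by Lemma~\ref{lem:initial}. Therefore
\[
 \|f_s(t)-F^\ell(t)\|_{L^1}\le1-\int F^\ell(t)\le\|F^\ell(t)-n(t)^{\otimes s}\|_{L^1}.
\]
The total error is at most $14P\eta\le\eps^{1/(2d)}$.
\end{proof}

\section{Scope and Further Consequences}\label{sec:scope}

\begin{enumerate}[label=(\roman*)]
\item The theorem falls short of the scale $|\log\eps|$ by a factor $\log|\log\eps|$. Lemma~\ref{lem:weights} needs only $\bar\alpha\Theta T\le c\log P$, for a small $c$. The loss comes from the cut, whose union bound forces $J_{\ell-1}/J_\ell$ to be a power of $L$.
\item Dimension two is not covered. There the hyperplane $v+\omega^\perp$ is a line, \eqref{eq:frostman} fails, and a single Lipschitz curve can meet every ray of the resulting fan.
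\item We do not claim that the exponent $1/(2d)$ is optimal. It comes from balancing the jam volume $\eps^2\zeta^{-3d}$ against the avoidance bound $\zeta$.
\item The gradient hypothesis is used only for \eqref{eq:defect}, where $\zeta$ in place of $\eps$ would suffice. It can therefore be weakened to $|n_0(x+a,v)-n_0(x,v)|\le A|a|^{3/(5d)}e^{-2\beta|v|^2}$, with the same proof and conclusion.
\end{enumerate}

\appendix
\section{Parameter Order and Arithmetic Closure}\label{app:parameters}

The constants are chosen in the order
\[
 d,\beta\ \longrightarrow\ C_1\ \longrightarrow\ C_2,\,c_1\ \longrightarrow\ \sigma\ \longrightarrow\ c_0\ \longrightarrow\ \eps_0 .
\]
The constants $C_1,C_2\ge1$ are fixed by Lemma~\ref{lem:weights}, and $c_1\le1$ by Lemmas~\ref{lem:weights} and~\ref{lem:apriori}. None of them depends on $\sigma$.

Only finitely many exponents occur in the factors $P^C$ and $W^C$. Let $C_*\ge1$ bound them all; it depends only on $d$. Take $\sigma=1/(100dC_*)$. Then
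\[
 P^{C_*}/W\le\eps^{\sigma/2},\qquad
 P^{C_*}W^{C_*}\zeta/\eta\le\eps^{1/(20d)-1/(50d)},\qquad
 14P\eta\le\eps^{1/(2d)}
\]
for small $\eps$. The remaining exponent comparisons hold for every $d\ge3$:
\[
 \frac3{5d}\le\frac15=2-3d\cdot\frac3{5d},\qquad
 (k-2)\frac3{5d}=\frac{6(d^2-1)}{5d}\ge d-1,\qquad
 1-\frac3{5d}\ge\frac3{5d}.
\]
The first two are used in Lemma~\ref{lem:jam}, and the third gives $\delta\le\zeta$.

By \eqref{eq:range}, $\bar\alpha\Theta T\le C_1c_0L/\log L=o(\log P)$. In particular $\bar\alpha$, $\Theta$ and $T$ are at most $L$, and $e^{C\bar\alpha\Theta T}=P^{o(1)}$. The number of layers satisfies $\mathfrak L\le1+Cc_0L/\log L$. Choose $c_0\le\sigma^2/3$ so small that $\lceil L\rceil^{3\mathfrak L}\le P^{1/4}$ for small $\eps$. Then $2J_0\le P$ and $8^{\mathfrak L}\le P$. This proves \eqref{eq:arith}. Every condition on $\eps_0$ involves only $d$ and $\beta$, so the theorem is uniform over the range \eqref{eq:range}.

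\begin{thebibliography}{99}

\bibitem{Alexander} R.~K. Alexander, \emph{The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{BGS} T.~Bodineau, I.~Gallagher and L.~Saint-Raymond, \emph{The Brownian motion as the limit of a deterministic system of hard-spheres}, Invent. Math. \textbf{203} (2016), 493--553.

\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella, \emph{Cluster expansion for a dilute hard sphere gas dynamics}, J. Math. Phys. \textbf{63} (2022), 073301.

\bibitem{Bourbaki} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella, \emph{Derivation of the Boltzmann equation from hard-sphere dynamics (after Y.~Deng, Z.~Hani, and X.~Ma)}, S\'eminaire Bourbaki 1247, arXiv:2602.04407.

\bibitem{BFK} D.~Burago, S.~Ferleger and A.~Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. \textbf{147} (1998), 695--708.

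\bibitem{Carleman} T.~Carleman, \emph{Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann}, Acta Math. \textbf{60} (1933), 91--146.

\bibitem{DHMlong} Y.~Deng, Z.~Hani and X.~Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818v3, to appear in Ann. of Math.

\bibitem{DHMtorus} Y.~Deng, Z.~Hani and X.~Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{DJW} Y.~Deng, N.~Jiang and Y.~Wu, \emph{Long time derivation of the Boltzmann equation from dynamics of short-range potentials}, arXiv:2611.20208.

\bibitem{Denlinger} R.~Denlinger, \emph{Structure of correlations for the Boltzmann--Grad limit of hard spheres}, arXiv:1707.02274.

\bibitem{GST} I.~Gallagher, L.~Saint-Raymond and B.~Texier, \emph{From Newton to Boltzmann: hard spheres and short-range potentials}, Zurich Lectures in Advanced Mathematics, EMS, 2014.

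\bibitem{GPV} I.~M. Gamba, V.~Panferov and C.~Villani, \emph{Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech. Anal. \textbf{194} (2009), 253--282.

\bibitem{Grad} H.~Grad, \emph{Principles of the kinetic theory of gases}, Handbuch der Physik, vol.~12, Springer, 1958, 205--294.

\bibitem{Hua} Z.~Hua, \emph{A periodic long-time Boltzmann--Grad limit in every fixed dimension $d\ge4$}, arXiv:2609.29566.

\bibitem{Lanford} O.~E. Lanford III, \emph{Time evolution of large classical systems}, Lecture Notes in Physics, vol.~38, Springer, 1975, 1--111.

\bibitem{OpenAI} OpenAI, \emph{The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{PS} M.~Pulvirenti and S.~Simonella, \emph{The Boltzmann--Grad limit of a hard sphere system: analysis of the correlation error}, Invent. Math. \textbf{207} (2017), 1135--1237.

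\bibitem{Qi} C.~Qi, \emph{Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability}, arXiv:2610.31570.

\bibitem{Simonella} S.~Simonella, \emph{Evolution of correlation functions in the hard sphere dynamics}, J. Stat. Phys. \textbf{155} (2014), 1191--1221.

\end{thebibliography}
\end{document}
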